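\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\def\calO{{\mathcal O}}\def\calC{{\mathcal C}}\def\calG{{\mathcal G}}
\def\calH{{\mathcal H}}\def\calT{{\mathcal T}}\def\calX{{\mathcal X}}
\def\bfA{{\bf A}}\def\bfF{{\bf F}}\def\bfG{{\bf G}}\def\bfP{{\bf P}}\def\bfZ{{\bf Z}}
\def\oM{{\overline M}}\def\Spec{{\rm Spec}}\def\Fil{{\rm Fil}}
\newtheorem{theor}{Theorem}[subsection]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{conj}[theor]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\newtheorem{exam}[theor]{Example}

\begin{document}
\title{Regular alterations of separable degree prime to $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abramovich and Oort conjectured that every variety of characteristic $p$ has a regular alteration of separable degree one. Gabber's theorem allows one to avoid any given prime in the degree, except for $p$. We treat the prime $p$ over sufficiently imperfect fields: if $[k:k^p]\ge p^{2d}$, then every $d$-dimensional $k$-variety has a regular alteration whose separable degree is prime to $p$. The main step proves the conjecture itself, over these fields, for a class of wild quotients. This class contains all linear quotients, and all quotients of products of curves, by finite $p$-groups.
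\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Temkin proved in \cite{Tem2} that a valuation on a variety $X$ of characteristic $p$ can be uniformized after a purely inseparable extension of $k(X)$. The extension depends on the valuation, and he singled out the global version as the next problem. By de Jong \cite{dJ2}, a purely inseparable alteration of $X$ has the form $Y/G$, with $Y$ regular and $G$ finite. So the global problem is one about wild quotient singularities. In this paper we remove such singularities when $G$ is a $p$-group and its action is in a normal form that can be achieved in de Jong's construction. The price is a lower bound on $[k:k^p]$ which depends only on the dimension, and not on $G$.

A variety is an integral separated scheme of finite type over a field $k$ of characteristic $p>0$. The {\em $p$-rank} of $k$ is $\log_p[k:k^p]$; finite extensions do not change it. The {\em separable degree} of an alteration $W\to X$ is that of $k(W)/k(X)$.

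\subsection{Known results}
The following is known about regular alterations $W\to X$.

(i) They exist, and over a perfect field they can be chosen separable \cite{dJ1}.

(ii) The degree can be made prime to a given prime $\ell\ne p$, by Gabber \cite[Exp.~X]{ILO}. It can even be made a power of $p$, by Temkin \cite{Tem3}. Neither method controls the $p$-part of the separable degree.

(iii) Degree one is possible in dimension at most three \cite{CP}. Resolution in large characteristic is the subject of the recent report \cite{PS}. Proofs of resolution in general have also been announced, for example in \cite{Hu}. We use none of these results.

\subsection{The main results}
\begin{conj}[{\cite[2.9]{AO}, \cite[1.3.1]{Tem2}}]\label{aoconj}
Every variety has a regular alteration of separable degree one.
\end{conj}

\begin{theor}\label{mainth}
Let $X$ be a variety of dimension $d$ over a field of $p$-rank at least $2d$, and let $Z\subsetneq X$ be closed. There is a projective alteration $W\to X$ of separable degree prime to $p$ such that $W$ is regular and the preimage of $Z$ is a strict normal crossings (snc) divisor.
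\end{theor}

The theorem applies to finitely generated fields of transcendence degree at least $2d$ over $\bfF_p$, and to $k(t_1,\dots,t_{2d})$ for any $k$. Together with (ii) above, it gives the numerical form of the conjecture.

\begin{cor}
For $X$ as in Theorem \ref{mainth}, the greatest common divisor of the separable degrees of the regular alterations of $X$ is one.
\end{cor}

Theorem \ref{mainth} is deduced from the following case of the conjecture. Roughly, an action on a toroidal variety is {\em admissible} if the fixed locus of each $p$-element is a union of strata; see Definition \ref{admdef}.

\begin{theor}\label{quotth}
Let $(Y,D,G)$ be an admissible triple of dimension $d$ over a field of $p$-rank at least $2d$, with $G$ a $p$-group. Then $Y/G$ has a regular projective purely inseparable alteration on which the preimage of $D/G$ is an snc divisor.
\end{theor}

By Example \ref{admexam} we obtain:

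\begin{cor}
Let $k$ have $p$-rank at least $2d$. Conjecture \ref{aoconj} holds for $\bfA^d_k/G$, where $G\subset{\rm GL}_d(k)$ is a finite $p$-group. It also holds for $(C_1\times\dots\times C_d)/G$, where the $C_i$ are smooth projective geometrically connected curves and $G\subset\prod{\rm Aut}_k(C_i)$ is a finite $p$-group.
\end{cor}

\begin{rem}
These results fall short of Conjecture \ref{aoconj} in two ways. They say nothing over perfect fields, since the differentials of the ground field are used in an essential way. Also, the proof needs a central series of $G$. For a general variety we must therefore pass to a Sylow subgroup, and its index is the separable degree that remains.
\end{rem}

\subsection{Overview}
In \S\ref{admsec} we refine de Jong's induction to make the Galois action admissible. In \S\ref{rootsec} we prove a Bertini lemma for roots of sections and use it to extract roots of the boundary. In \S\ref{degsec} we degenerate $G$ along the boundary to an infinitesimal group scheme. This produces a regular stack with coarse space $Y/G$. In \S\ref{killsec} we remove its stabilizers, one layer of the central series at a time, by purely inseparable torsors.

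Such a torsor is regular if the functions on the coarse space have enough independent differentials on the stack. At the start, the constants supply $2d$ of them. Each layer uses up $d$, and the number of layers is not bounded in terms of $d$. The key point is that {\em removing a layer creates $d$ new independent differentials}, so the process never runs out.

Several tools are borrowed. The degeneration of $G$ is a several-parameter form of Larson's Hopf orders \cite{Lar}, and its layers are Tate--Oort groups \cite{TO}. The roots of the boundary are an inseparable form of Kawamata's covering trick \cite{Kaw}. Roots of general sections were studied by Koll\'ar \cite{Kol}, and finite flat covers of smooth stacks by smooth schemes by Kresch and Vistoli \cite{KV}.

\section{Admissible actions}\label{admsec}

\subsection{Definition and examples}
A pair $(Y,D)$ is {\em toroidal} over $k$ if \'etale-locally it is \'etale over a toric $k$-variety with its boundary. We write $\oM$ for its sheaf of sharp monoids. Strata are taken connected, and they are smooth over $k$. If $G$ acts on $Y$, then $G_y$ denotes the inertia group of $y$. A {\em $p$-element} is an element of $p$-power order.

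\begin{defin}\label{admdef}
An {\em admissible triple} $(Y,D,G)$ over $k$ is a projective toroidal $k$-variety $(Y,D)$ with a $k$-linear action of a finite group $G$, such that for each geometric point $y$:

(a) $G_y$ acts trivially on $\oM_y$;

(b) each $p$-element of $G_y$ acts trivially on the stratum of $y$.
\end{defin}

\begin{exam}\label{admexam}
(i) Let $G$ act on smooth projective curves $C_1,\dots,C_d$ as in the corollary. Mark the points of $C_i$ at which the image of $G$ in ${\rm Aut}(C_i)$ has non-trivial inertia. The product of the marked curves is admissible.

(ii) Let a $p$-group $G$ act linearly on $\bfP^d$. Choose a finite $G$-stable $\bfF_p$-space $\Lambda$ of linear forms which spans all linear forms over $k$. Blow up all intersections of the hyperplanes defined by $\Lambda$, in order of increasing dimension \cite{DP}. The strata correspond to chains of such intersections. They are products of hyperplane complements in spaces $\bfP(V/V')$, with $V'\subset V$ consecutive in the chain. If $\sigma$ fixes a point, it preserves the chain. Being unipotent, it fixes a vector $x\in V/V'$ representing the corresponding coordinate of the point. If $f\in\Lambda$ vanishes on $V'$, then $\sigma f-f\in\Lambda$ vanishes on $V'$ and at $x$, hence on $V$. So $\sigma$ is trivial on $V/V'$, and the action is admissible.
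\end{exam}

\subsection{Subdivisions}
\begin{lem}\label{sublem}
Let $(Y,D,G)$ be admissible, with $G$ a $p$-group acting faithfully. After an equivariant projective toroidal modification the following conditions hold.

{\rm(S1)} $Y$ is regular, and $D=D_1+\dots+D_n$ is snc with each $D_i$ regular and $G$-stable.

{\rm(S2)} For each $y$, the inertia groups of the components of $D$ through $y$ are totally ordered, and $G_y$ is the largest of them. If $y\notin D$ then $G_y=1$.
\end{lem}
\begin{proof}
Any equivariant toroidal modification $Y'\to Y$ preserves admissibility. Indeed, if $y'\mapsto y$ then $G_{y'}\subset G_y$, and $\oM_{y'}^{\rm gp}$ is a quotient of $\oM_y^{\rm gp}$. The stratum of $y'$ is \'etale-locally a torsor under a split torus over the stratum of $y$. A $p$-element of $G_y$ acts on it through a section of the torus of $p$-power order, hence trivially.

Apply the functorial desingularization of toroidal varieties \cite[Exp.~VIII, \S3.4]{ILO} and a barycentric subdivision to make $Y$ smooth and $D$ snc. Then subdivide barycentrically once more. The new components $E_S$ are indexed by the old boundary strata $S$, and the inertia group of $E_S$ is that of $S$. Components meet only if the closures of their strata are nested. In particular, distinct $G$-conjugate components are disjoint, and we can take their orbits as the $D_i$. A point over $S$ lies on $E_S$, which gives (S2).
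\end{proof}

\subsection{Admissible alterations}
Let a finite group $G$ act on a variety $X$, not necessarily faithfully. A {\em Galois alteration} of $(X,G)$ is a surjection $G'\to G$ of finite groups with kernel $N$, together with a $G'$-equivariant alteration $X'\to X$ such that $k(X')^N/k(X)$ is purely inseparable. Galois alterations are closed under composition, and any alteration is dominated by one.

We use the stable modification theorem \cite[\S1]{Tem1} in the following form. Let $\calC\to B$ be a flat projective curve with smooth generic fiber, and let $E\subset\calC$ be finite, flat and generically \'etale over $B$. After replacing $B$ by a normal alteration, there is a unique modification $(\calC',E')\to(\calC,E)$, trivial on the generic fiber, such that $(\calC',E')$ is a semistable pointed curve and each contracted rational component of a geometric fiber has at least three special points. It is projective, and it is equivariant by uniqueness. The flatness assumptions can always be achieved by a modification of $B$ \cite{RG}.

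\begin{prop}\label{altprop}
Let a finite group $G$ act on a projective $k$-variety $X$, and let $Z\subsetneq X$ be closed. There are a Galois alteration $(Y,G')$ of $(X,G)$ and a divisor $D$ containing the preimage of $Z$ such that $(Y,D,G')$ is admissible over a finite extension of $k$.
\end{prop}
\begin{proof}
We follow the induction on $d=\dim X$ of \cite{dJ2}, with additional marked points. We keep the letter $G$ for the group after each Galois alteration. For $d=0$ take $Y=X$, viewed over $k(X)^G$.

Step 1. {\it Construction.} Choose a $G$-stable subfield $F\subset k(X)$ of transcendence degree $d-1$ over $k$ which is algebraically closed in $k(X)$. After a finite $G$-stable purely inseparable extension of $F$, the field $k(X)$ is the function field of a smooth projective geometrically connected $F$-curve $C$. Choose equivariant projective models of $F$ and $C$, the latter dominating $X$. After a Galois alteration of the base we get an equivariant semistable model $\calC_0\to B$ dominating $X$.

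Let $\calC_1$ be the blow up of $\calC_0$ along the first Fitting ideal of $\Omega_{\calC_0/B}$. At a node $uv=\pi$ this ideal is $(u,v)$. Cover $\calC_1$ by finitely many $G$-stable affine opens, and choose a finite set $\Lambda\subset F(C)$ containing $k$-algebra generators for each of them. Let $E\subset C$ be a finite $G$-stable set which contains the preimage of $Z$ and the zeros and poles of all non-zero functions $\sigma f-f$, with $\sigma\in G$ and $f\in\Lambda$.

After a Galois alteration of $B$, the points of $E$ are rational and the strict transform of $(\calC_1,\overline E)$ has a stable modification, which we denote by $(Y,E)$. Outside a proper closed subset of $B$, the curve $Y$ is smooth and $E$ contains both the preimage of $Z$ and the divisors of the above functions. By induction, after one more Galois alteration this subset lies in a divisor $D_B$ such that $(B,D_B,G)$ is admissible. Let $D$ be the union of $E$ and the preimage of $D_B$. Then $(Y,D)$ is toroidal, because the parameter of each node is invertible outside $D_B$. The new group acts on $\Lambda$ through the old one, so the list of functions $\sigma f-f$ has not changed.

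From now on $\calC_0$ and $\calC_1$ denote the strict transforms over the new $B$. Let $\sigma$ fix a geometric point $y$ of $Y$, with images $y_0\in\calC_0$ and $b\in B$. The fiber of $Y\to\calC_0$ over $y_0$ is a point or a tree of rational curves. Such a tree is attached to the rest of $Y_b$ at one point if $y_0$ is smooth, and at two points if $y_0$ is a node.

Step 2. {\it Condition {\rm(a)}.} Since $\sigma$ is trivial on $\oM_b$, we only have to exclude that $y$ is a node whose branches are exchanged. In that case $y_0$ is a node $uv=\pi$, the point $y$ separates its two branches, and $\sigma$ exchanges the ideals $(u)$ and $(v)$. The ideal $(u,v)$ is invertible on $Y$, so by symmetry $u/v$ is a unit at $y$. But $u$ and $v$ map to opposite generators of $\oM_y^{\rm gp}/\oM_b^{\rm gp}\cong\bfZ$, a contradiction.

Step 3. {\it Condition {\rm(b)}.} Let $\sigma$ be a $p$-element, and let $S$ and $T$ be the strata of $y$ and $b$. We know that $\sigma$ is trivial on $T$. If $y$ is a node or lies on $E$, then $S\to T$ is \'etale and we are done. Otherwise, let $\Gamma$ be the component of $Y_b$ through $y$. If $\Gamma$ lies on the chain joining the branches of a node $uv=\pi$ of $\calC_0$, and $u/v$ is generically a unit along $\Gamma$, then $u/v$ restricts to a constant multiple of $x^2$ for a coordinate $x$ on $\Gamma$. We then call $\Gamma$ the {\em middle} component. The middle components are precisely those contracted in $\calC_0$ but not in $\calC_1$.

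Suppose that $\Gamma$ is not contracted in $\calC_1$. Let $f\in\Lambda$ be one of the generators of an affine open containing the image of $y$. If $\sigma f-f\neq0$, then near $y$ it is a unit times a monomial from $B$. It vanishes at $y$, so it vanishes on $S$. Thus $S\to\calC_1$ is $\sigma$-invariant. This map is generically an embedding, except in the middle case, where it is fiberwise $x\mapsto x^2$. So its general geometric fibers have fewer than $p$ points, and $\sigma$ is trivial on $S$.

Suppose that $\Gamma$ is contracted in $\calC_1$. Then it is rational and has at least three special points. Moreover, $\sigma$ fixes a node of $\Gamma$: otherwise $\Gamma$ would lie on a chain reversed by $\sigma$, and the symmetry argument of Step 2 would make it the middle component. A $p$-element of ${\rm PGL}_2$ with two fixed points is trivial, so $\sigma$ is trivial on $\Gamma$. Over the strict henselization of $T$ at $b$ all nodes persist. Hence $\Gamma$ extends to a $\bfP^1$-bundle with three disjoint sections preserved by $\sigma$, and $\sigma$ is trivial on $S$.
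\end{proof}

\section{Roots of general sections}\label{rootsec}
From now on $d\ge1$, the field $k$ has $p$-rank at least $2d$, and $q>1$ denotes a power of $p$. All differentials are absolute, that is, taken over $\bfF_p$. The index $s$ runs through $1,\dots,d$.

\subsection{Rich models}
Let $P$ be a regular scheme with an snc divisor, and let $\xi\in P$. We write $c(\xi)$ for the number of components through $\xi$ and $S_\xi$ for their intersection, and we set $\Omega_\xi=\Omega_{S_\xi}\otimes k(\xi)$.

\begin{lem}\label{rootlem}
Let $h_1,\dots,h_d$ be functions whose differentials are independent in $\Omega_\xi$. Then $P'=P[z_1,\dots,z_d]/(z_s^q-h_s)$ is regular at the point $\xi'$ over $\xi$, the pullback of the divisor is snc there, and
$$\Omega_{\xi'}=\bigl(\Omega_\xi\otimes k(\xi')\bigr)/\langle dh_1,\dots,dh_d\rangle\ \oplus\ \bigoplus_s k(\xi')\,dz_s.$$
\end{lem}
\begin{proof}
The functions $z_s^q-h_s$ have independent differentials at $\xi'\in S_\xi\times\bfA^d$. So, together with the equations of the divisor, they are part of a regular system of parameters of $P\times\bfA^d$. The formula is the conormal sequence.
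\end{proof}

By a {\em model} we mean an integral regular $d$-dimensional algebraic stack $\calX$ with an snc divisor, called the boundary, such that $\calX$ is the quotient of a projective $k$-scheme by a finite flat groupoid. Its coarse space $X$ is a projective variety. The map $f\colon\calX\to X$ is a homeomorphism, and $f_*\calO_\calX=\calO_X$.

For $x\in\calX$ choose a smooth morphism $P\to\calX$ from a scheme and a point $\xi$ over $x$. Let $I_\xi\subset\Omega_\xi$ be the subspace spanned by the differentials of the elements of $\calO_{X,f(x)}$, and set $\rho(x)=\dim I_\xi$. This number does not depend on the choices, since smooth morphisms induce injections on the spaces $\Omega_\xi$. It can also be computed on an \'etale neighborhood of $f(x)$. We call $\calX$ {\em rich} if
$$\rho(x)\ge 2d-c(x)\quad\text{for all }x\in\calX.$$
Sections of the $p$-th power of a line bundle will be differentiated in trivializations that are $p$-th powers. The result is well defined up to a unit.

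\begin{lem}\label{bertlem}
Let $\calX$ be rich, and let $N$ and $L$ be line bundles on $X$ with $L$ ample. For all large $m$ the bundle $N_m=N^p\otimes L^{qm}$ has the following property. Given a smooth covering $P\to\calX$ of finite type and $g_1,\dots,g_d\in H^0(P,N_m)$, there are $T_1,\dots,T_d\in H^0(X,N_m)$ such that:

{\rm(i)} the $T_s$ have no common zero on the boundary;

{\rm(ii)} each point of $\calX$ has a lift $\xi\in P$ at which the $d(T_s-g_s)$ are independent in $\Omega_\xi$.
\end{lem}
\begin{proof}
At each point $x$ choose $2d-c(x)$ local functions on $X$ with independent differentials. They stay independent near $x$ in its stratum, so finitely many such families suffice. Multiply these functions, and the function $1$, by the $p$-th power of a local generator of $N$ and by the $q$-th power of a suitable section of $L^m$ not vanishing at $x$. For all large $m$ we obtain global sections $b_1,\dots,b_l$ of $N_m$ without base points, whose differentials span a space of dimension at least $2d-c(\xi)$ in each $\Omega_\xi$.

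Set $T_s=\sum_a\lambda_{sa}b_a$ with $\lambda_{sa}\in k^p$, so that $dT_s=\sum_a\lambda_{sa}\,db_a$. Condition (i) holds for general $\lambda$, as the boundary has dimension $d-1$. For each stratum of $\calX$ of codimension $c$, choose a finite union $\Sigma$ of locally closed subvarieties of $P$, of dimension at most $d-c$, that maps onto it. For $\xi\in\Sigma$, the $\lambda\in\bfA^{dl}_{k(\xi)}$ for which the $d$ vectors $\sum_a\lambda_{sa}db_a-dg_s$ are dependent form a set of codimension at least
$$(2d-c)-d+1>\dim\Sigma.$$
These sets form a constructible subset of $\Sigma\times\bfA^{dl}$, because the module of absolute differentials of a finite type $k$-scheme is locally the sum of a coherent module and a free one. Its projection to $\bfA^{dl}$ is not dense. Since $k^p$ is infinite, we can choose $\lambda$ outside all these projections.
\end{proof}

\subsection{Roots of the boundary}
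\begin{prop}\label{kumprop}
Let $(Y,D,G)$ be as in the conclusion of Lemma \ref{sublem}, and let $Q$ be a power of $p$. There is a finite purely inseparable extension $K'$ of $k(Y)^G$ such that, after replacing $Y$ by its normalization in $k(Y)K'$ and $D$ by its reduced preimage, we have {\rm(S1)}, {\rm(S2)} and the following.

{\rm(S3)} Each $D_i$ is the pullback of a Cartier divisor $\overline D_i$ on $Y/G$.

{\rm(S4)} The inertia group of each component $D'$ of $D$ acts trivially on the subscheme $QD'$.

{\rm(S5)} The model $[Y/G]$ is rich.
\end{prop}
\begin{proof}
Initially the strata are smooth over $k$. So $\Omega_k\otimes k(y)$ injects into $\Omega_y$, and $\rho\ge2d$ everywhere. We treat the $D_i$ one after another. Treating $D_i$ will lower $\rho$ by at most one along $D_i$ and will not lower it elsewhere, so $[Y/G]$ stays rich throughout. Inertia groups do not change under purely inseparable covers, so (S2) is preserved.

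Let $N$ be the line bundle on $Y/G$ defined by the norm of $D_i$. Put $e=p|G|$ and $q=eQ$. If $t$ is a local equation of $D_i$, then the canonical section of $N^p$ is
$$\nu=\Bigl(\prod_{\sigma\in G}\sigma t\Bigr)^p=t^eu^p,\qquad u\text{ a unit}.$$
Take $T_1,\dots,T_d$ from Lemma \ref{bertlem} with $P=Y$ and $g_s=0$. Adjoin to $k(Y)^G$ the $q$-th roots of the $T_s/\nu$, which are rational sections of a $q$-th power. Let $Y'$ be the resulting normalization of $Y$.

Outside $D_i$ the scheme $Y'$ is given by $z_s^q=T_s/\nu$. By Lemma \ref{rootlem} it is regular with snc boundary. The $z_s$ are invariant, so $\rho$ does not decrease.

Near a point of $D_i$ we may assume that $T_1$ is a unit. Consider the equations
$$v^e=u^p/T_1,\qquad z_s^q=T_s/T_1\ \ (s\ge2),\qquad \varpi^Q=tv.$$
The right hand sides of the first $d$ equations have independent differentials. So these equations define a regular scheme with snc boundary; the proof of Lemma \ref{rootlem} allows different exponents. The last equation extracts a root of a boundary coordinate. This preserves regularity and the snc property, and does not change the stratum. Since $\varpi^q=\nu/T_1$, the resulting scheme is $Y'$. The functions $\varpi,z_2,\dots,z_d$ are invariant. Hence (S3) holds for $D_i$, and $\rho$ decreases by at most one.

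For (S4), note that $\sigma v=v\cdot t/\sigma t$. Suppose that $\sigma$ fixes a component of $D_i$ pointwise. Then $\sigma t/t$ restricts there to a $p$-power root of unity, hence to $1$. So $\sigma$ is trivial on $Y'$ modulo $(t)=(\varpi^Q)$. Suppose next that $\sigma$ is trivial on $QD'$ for a component $D'$ treated earlier. Since $t$ is not a zero divisor on $QD'$, we have $\sigma t/t=1$ there. So $\sigma$ is trivial on the pullback of $QD'$ as well.
\end{proof}

\section{Degeneration of the group}\label{degsec}
Let $G$ have order $p^r$. Fix normal subgroups $G=G_0\supset\dots\supset G_r=1$ and isomorphisms $G_{j-1}/G_j\cong\bfZ/p$. Then $[G,G_{j-1}]\subset G_j$. We say that a subgroup $H$ {\em jumps at $j$} if $H\cap G_{j-1}\ne H\cap G_j$. Put $n_j=p^{2j}$, and fix a power $Q>n_r$ of $p$.

Let $(Y,D)$ satisfy (S1)--(S5), with each $D_i$ a single orbit of components, and set $X_0=Y/G$. Define a Cartier divisor on $X_0$ by
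$$\Delta_j=n_j\sum\overline D_i,$$
where the sum is over those $i$ for which the inertia groups of the components of $D_i$ jump at $j$.

\subsection{Charts}
A {\em chart} consists of an affine \'etale $X_0$-scheme $V$, a subgroup $H\subset G$, and an open and closed $H$-stable subscheme $U\subset Y\times_{X_0}V$ with $Y\times_{X_0}V=G\times^HU$. We require that each non-empty $D_i\cap U$ is irreducible and has an equation $\varpi_i\in\calO(V)$, and that the inertia groups $H_i$ of these divisors are totally ordered. The $H_i$ are normal in $H$.

A chart is {\em centered} at a geometric point $y\in U$ if $H=G_y$ and all non-empty $D_i\cap U$ contain $y$. Such charts exist for each $y$, by (S2) and spreading out from the strict henselization.

For $\sigma\in H\cap(G_{j-1}\setminus G_j)$ put
$$\delta(\sigma)=\prod_{i:\ \sigma\in H_i}\varpi_i^{n_j}.$$
Let $\calH_j\subset\calO(V)[\prod\varpi_i^{-1}][H]$ be the $\calO(V)$-subalgebra generated by the elements $(\sigma-1)/\delta(\sigma)$ with $1\ne\sigma\in H\cap G_j$.

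For each jump $j$ of $H$ choose $\sigma_j\in H\cap(G_{j-1}\setminus G_j)$. If some $H_i$ jumps at $j$, choose $\sigma_j$ in the smallest such $H_i$. Then $\sigma_j\in H_i$ if and only if $H_i$ jumps at $j$. In particular, $\delta_j=\delta(\sigma_j)$ is an equation of $\Delta_j$. Set $u_j=\sigma_j-1$.

\begin{lem}\label{pbwlem}
The module $\calH_j$ is free on the ordered monomials $\prod_{l>j}(u_l/\delta_l)^{e_l}$, where $l$ runs through the jumps of $H$ and $0\le e_l<p$.
\end{lem}
\begin{proof}
Replacing $H$ and $H_i$ by their intersections with $G_j$, we may assume that $j=0$. Fix $i$. Give $\tau-1$ the weight $n_l$ if $\tau\in H_i\cap(G_{l-1}\setminus G_l)$, and the weight $0$ if $\tau\notin H_i$. Let $\Fil^w\subset\bfF_p[H]$ be spanned by the products of such elements of total weight at least $w$. This filtration is multiplicative. It is finite because the augmentation ideal is nilpotent.

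Consider the associated graded algebra. Its degree zero part is $\bfF_p[H/H_i]$. If $\tau-1$ has weight $n_l$, then its class is a multiple of the class of $u_l$. For a jump $l$ of $H_i$, both $\sigma_l^p$ and $[H,\sigma_l]$ lie in $H_i\cap G_l$. Since $n_{l+1}>pn_l\ge2n_l$, the classes of these $u_l$ are central and have $p$-th power zero. So the classes of the $|H|$ ordered monomials $u^e$ span the graded algebra, and hence form a basis. Therefore $\Fil^w$ is spanned by the monomials of weight at least $w$.

This holds for every $i$, with the same monomials. The weight of $u^e$ for the index $i$ is the exponent of $\varpi_i$ in $\delta^e$. It follows that $\bigoplus_e\calO(V)\,u^e/\delta^e$ is closed under multiplication and contains all generators of $\calH_0$.
\end{proof}

\subsection{The stack}
For $h=(\sigma-1)/\delta(\sigma)$, the coproduct of the group algebra sends $h$ to $h\otimes1+1\otimes h+\delta(\sigma)h\otimes h$, and the antipode sends $h$ to another generator. So $\calH_j$ is a cocommutative Hopf algebra. Its dual is the algebra of functions on a finite flat $V$-group scheme $\calG_j$, which equals $H\cap G_j$ outside the boundary. Put $\calG=\calG_0$.

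By Lemma \ref{pbwlem} the $\calG_j$ are closed subgroups of $\calG$. By flatness they are normal, and $\calG_{j-1}/\calG_j$ is central in $\calG/\calG_j$. If $H$ does not jump at $j$, this quotient is trivial. If it does, then $\calH_{j-1}$ surjects onto the order generated by $u_j/\delta_j$ in the group algebra of $\bfZ/p$. This identifies $\calG_{j-1}/\calG_j$ with the Tate--Oort group
\begin{equation}\label{toeq}
\Gamma_j=\ker\bigl(\calO(\Delta_j)\to\calO(p\Delta_j),\quad z\mapsto z^p-\delta_j^{p-1}z\bigr),
\end{equation}
in which $1\in\bfZ/p$ corresponds to the canonical section $z=\delta_j$. Note that $\Gamma_j$ is defined on all of $X_0$, and its fibers along $\Delta_j$ are $\alpha_p$.

By (S4), $(\sigma-1)\calO(U)\subset\prod_{i:\,\sigma\in H_i}\varpi_i^Q\,\calO(U)$. So $\calH_0$ acts on $\calO(U)$, and the action of $H$ on $U$ extends to $\calG$. If the chart is centered at $y$, each generator of $\calH_0$ maps $\calO(U)$ into the ideal of $y$, because $Q>n_r$. So the whole fiber of $\calG$ fixes $y$.

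The action induces a finite flat groupoid on $Y\times_{X_0}V$. Suppose that a chart $(V',H',U')$ refines $(V,H,U)$. Then $H'$ contains $H_i$ whenever $\overline D_i$ meets $V'$, so over $V'$ we have $\calH_0=\bigoplus_{h\in H/H'}h\calH'_0$. Thus both charts define the same groupoid, and these groupoids glue to a finite flat groupoid $R$ on $Y$.

\begin{prop}\label{stackprop}
The stack $\calX_0=[Y/R]$ is a rich model with coarse space $X_0$, and $\calX_0\to X_0$ is an isomorphism outside the boundary.
\end{prop}
\begin{proof}
Outside $D$ the groupoid is that of the free action of $G$. By flatness, $R$ and $G$ have the same invariants. Since $Y\to\calX_0$ is faithfully flat, $\calX_0$ and the intersections of the pullbacks of the $\overline D_i$ are regular, of the expected dimensions. Finally, let $P\to\calX_0$ be smooth. Then $P\times_{\calX_0}Y$ is smooth over $Y$ and maps to $P$. So functions on $X_0$ with independent differentials on a stratum of $Y$ have independent differentials on the corresponding stratum of $P$. Richness follows from (S5).
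\end{proof}

\section{Removing the stabilizers}\label{killsec}

\subsection{The induction step}
Consider models $\calX$ with a finite flat universal homeomorphism $\calX\to\calX_0$, with boundary pulled back from $\calX_0$. On each chart, the restriction $\calX_V$ carries the $\calG$-torsor $\calT=\calX_V\times_{[U/\calG]}U$. We say that $\calX$ has {\em level $j$} if:

(L1) on each chart, the $\calG/\calG_j$-torsor $\calT/\calG_j$ is pulled back from the coarse space of $\calX_V$;

(L2) the stabilizer of each geometric point is the fiber of $\calG_j$ in a chart centered at its image.

Pullback from the coarse space is fully faithful on finite flat schemes, since $f_*\calO=\calO$. So (L1) can be checked \'etale-locally. The model $\calX_0$ has level $0$.

\begin{prop}\label{stepprop}
If there is a rich model of level $j-1$, where $1\le j\le r$, then there is a rich model of level $j$.
\end{prop}
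\begin{proof}
Let $\calX$ be the given model and $f\colon\calX\to X$ its coarse space. We write $\Delta$, $\delta$ and $\Gamma$ for the pullbacks of $\Delta_j$, $\delta_j$ and $\Gamma_j$.

Step 1. {\it The class of the layer.} Take a chart in which $H$ jumps at $j$, and set $W=X\times_{X_0}V$. This scheme is affine, so $H^2_{\rm fppf}(W,\Gamma)=0$ by \eqref{toeq}. By (L1), $\calT/\calG_{j-1}$ comes from a torsor on $W$. That torsor therefore lifts along the central extension
$$1\to\Gamma\to\calG/\calG_j\to\calG/\calG_{j-1}\to1.$$
The pullback of the lift differs from $\calT/\calG_j$ by a $\Gamma$-torsor $E$ on $\calX_V$, which is unique up to torsors from $W$. Let $A_E$ be the induced $\calO(\Delta)$-torsor. As $W$ is affine, its class
$$a_V\in H^1(\calX_V,\calO(\Delta))=H^0(W,R^1f_*\calO(\Delta))$$
does not depend on the lift. If $H$ does not jump at $j$, put $a_V=0$.

These classes are compatible with translation of charts by $G$, since $G$ centralizes $G_{j-1}/G_j$. They are also compatible with a refinement from $H$ to $H'$. If $H'$ jumps at $j$, a lift for $H'$ induces a lift for $H$ with the same $E$. If it does not, then $\calT/\calG_j$ comes from the coarse space over the smaller chart, and $E$ can be taken trivial there. So we obtain a section
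$$a\in H^0(X,R^1f_*\calO(\Delta)).$$
If $y$ does not lie over $\Delta_j$, then $G_y$ does not jump at $j$, by (S2). Hence $a$ vanishes outside $\Delta$ and is killed by a power of $\delta$. By \eqref{toeq} the Frobenius sends $a$ to $\delta^{p-1}a$. So the $q$-th power map sends $a$ to $\delta^{q-1}a$, and we fix $q$ for which this is zero.

Step 2. {\it The cover.} Let $L$ be a large power of an ample line bundle on $X$, and put $M=\calO(\Delta)\otimes L$. We may assume that $L$ is base point free, that $H^2(X,M)=H^1(X,M^q)=0$, and that Lemma \ref{bertlem} applies to $M^q$. Choose $\ell_1,\dots,\ell_d\in H^0(X,L)$ without common zeros on the boundary.

By the Leray spectral sequence, $\ell_sa$ is the image of the class of an $M$-torsor $A_s$ on $\calX$. The same sequence shows that the pushout of $A_s$ along the $q$-th power map $M\to M^q$ is trivial. So there are morphisms $\tau_s\colon A_s\to M^q$ with $\tau_s(z+m)=\tau_s(z)+m^q$.

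Choose a smooth covering $P\to\calX$ on which $M$ and the $A_s$ are trivial. On $P$ we have $\tau_s=z_s^q+g_s$, where $z_s$ is a coordinate on $A_s$. Take $T_1,\dots,T_d\in H^0(X,M^q)$ from Lemma \ref{bertlem} and define
$$\calX'=\{\tau_1=T_1,\dots,\tau_d=T_d\}\subset A_1\times_\calX\dots\times_\calX A_d.$$
Over $P$ this is given by $z_s^q=h_s$, with $h_s=T_s-g_s$. So $\calX'\to\calX$ is a finite flat universal homeomorphism. By Lemma \ref{rootlem}, $\calX'$ is regular with snc boundary. Thus it is a model; let $X'$ be its coarse space. Changing the trivializations of the $A_s$ adds $q$-th powers to the $h_s$, so it does not change the $dh_s$.

Step 3. {\it New functions on $X'$.} Near a point outside $\Delta$ the torsors $A_s$ are trivial on $\calX$. So there we may take
$$z_1,\dots,z_d\in\calO_{X'}.$$
Near a point of $\Delta$, pass to a centered chart. We may assume that $\ell_1$ does not vanish on it, and we use $\ell_1$ to trivialize $L$. Then $A_1\cong A_E$, and $A_s$ is the pushout of $A_1$ along multiplication by $\ell_s$. By \eqref{toeq}, $E$ is cut out in $A_E$ by a function $w$ satisfying $w(z+m)=w(z)+m^p-\delta^{p-1}m$. So, with compatible coordinates on $P$, the functions
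\begin{equation}\label{neweq}
w=z_1^p-\delta^{p-1}z_1+w_0,\qquad z_s-\ell_sz_1\quad(s\ge2)
\end{equation}
are defined on $\calX'_V$, and hence \'etale-locally on $X'$. Here $w_0$ is a function on $P$.

Step 4. {\it The model $\calX'$ has level $j$.} Outside $\Delta$ we have $\calG_j=\calG_{j-1}$ in centered charts, and the stabilizers do not change because the $A_s$ are locally trivial. Consider a point of $\Delta$. Over $\calX'_V$ the torsor $A_E$ has the tautological section $z_1$. So $E$ becomes the torsor $\{m:\ m^p-\delta^{p-1}m+w=0\}$, which comes from $X'$. This proves (L1).

The stabilizer of a geometric point of $\calX$ over $\Delta$ is the fiber of $\calG_{j-1}$. It acts on the fiber of $E$ through the surjection $\chi$ onto $\alpha_p$, whose kernel is the fiber of $\calG_j$. So it translates the fiber of $A_s$ by $\ell_s\chi$. As $\ell_1\ne0$, the stabilizer in $\calX'$ is $\ker\chi$. This proves (L2).

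Step 5. {\it The model $\calX'$ is rich.} Let $x\in\calX$, let $\xi\in P$ be a lift as in Lemma \ref{bertlem}(ii), and let $x'\in\calX'$ be the point over $x$. We show that $\rho(x')\ge\rho(x)$. By Lemma \ref{rootlem}, the image of $I_\xi$ in $\Omega_{\xi'}$ has dimension at least $\rho(x)-d$. If $x\notin\Delta$, the $d$ differentials $dz_s$ make up for this loss.

Let $x\in\Delta$. Then $\delta$ vanishes on $S_\xi$, so $dw=dw_0$ in $\Omega_{\xi'}$. We claim that
\begin{equation}\label{keyeq}
dw_0\notin I_\xi.
\end{equation}
Granting this, the image of $I_\xi+k(\xi)\,dw_0$ in $\Omega_{\xi'}$ has dimension at least $\rho(x)+1-d$. The other $d-1$ functions in \eqref{neweq} have differentials $dz_s-\ell_s\,dz_1$ modulo the image of $\Omega_\xi$, and these are independent. So $\rho(x')\ge\rho(x)$.

To prove \eqref{keyeq}, let $\kappa$ be an algebraic closure of $k(\xi)$, and let $\Sigma$ be the stabilizer of the corresponding $\kappa$-point of $\calX$. The morphism $B\chi\colon B\Sigma\to B\alpha_p$ is a gerbe, hence smooth. So the $\kappa[\varepsilon]/(\varepsilon^2)$-point of $B\alpha_p$ given by the non-trivial torsor $z^p=\varepsilon$ lifts to $B\Sigma$. Functions from $X$ are constant on $B\Sigma$. In particular, $B\Sigma\to\calX$ factors through the stratum of $x$. By smoothness of $P\to\calX$, our point lifts further to a morphism $\Spec\,\kappa[\varepsilon]/(\varepsilon^2)\to S_\xi$ centered at $\xi$.

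This morphism defines a derivation $\partial\colon\calO_{S_\xi,\xi}\to\kappa$, which kills all functions from $X$. On $S_\xi$ the torsor $E$ is given by $z^p+w_0=0$, and by construction its pullback to $\kappa[\varepsilon]/(\varepsilon^2)$ is non-trivial. Hence $\partial w_0\ne0$, and \eqref{keyeq} follows.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{quotth}]
We may assume that $d\ge1$ and that $G$ acts faithfully. Lemma \ref{sublem} replaces $Y/G$ by a projective modification, and Proposition \ref{kumprop} replaces it by a finite purely inseparable cover $X_0$. By Propositions \ref{stackprop} and \ref{stepprop} there is a model $\calX$ of level $r$. Its stabilizers are trivial, so it coincides with its coarse space and is a regular projective variety. It is finite and universally homeomorphic over $X_0$, so the extension of function fields is purely inseparable. Its boundary is snc and is the preimage of $D/G$.
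\end{proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
Using Chow's lemma, a projective closure and the blow up of the closure of $Z$, we may assume that $X$ is projective and that $Z$ is the support of a Cartier divisor. Apply Proposition \ref{altprop} to the trivial group. We get an admissible triple $(Y,D,G)$ over a finite extension of the ground field, such that $k(Y)^G/k(X)$ is purely inseparable and $D$ contains the preimage of $Z$. We may assume that $G$ acts faithfully.

Let $G_{(p)}\subset G$ be a Sylow $p$-subgroup. The triple $(Y,D,G_{(p)})$ is admissible, so Theorem \ref{quotth} gives a regular purely inseparable alteration $W\to Y/G_{(p)}$. The separable degree of $W\to X$ is $[G:G_{(p)}]$, which is prime to $p$. The preimage of $Z$ is a divisor contained in an snc divisor, so it is snc.
\end{proof}

\begin{thebibliography}{Tem3}
\bibitem[AO]{AO} Abramovich, D.; Oort, F.: {\it Alterations and resolution of singularities}, Progr. Math. {\bf 181}, Birkh\"auser, 2000, 39--108.
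\bibitem[CP]{CP} Cossart, V.; Piltant, O.: {\it Resolution of singularities of arithmetical threefolds}, J. Algebra {\bf 529} (2019), 268--535.
\bibitem[dJ1]{dJ1} de Jong, A. J.: {\it Smoothness, semi-stability and alterations}, Publ. Math. IHES {\bf 83} (1996), 51--93.
\bibitem[dJ2]{dJ2} de Jong, A. J.: {\it Families of curves and alterations}, Ann. Inst. Fourier {\bf 47} (1997), 599--621.
\bibitem[DP]{DP} De Concini, C.; Procesi, C.: {\it Wonderful models of subspace arrangements}, Selecta Math. {\bf 1} (1995), 459--494.
\bibitem[Hu]{Hu} Hu, Y.: {\it Introduction to universal equations and characteristic-free resolution}, arXiv:2608.10272.
\bibitem[ILO]{ILO} Illusie, L.; Laszlo, Y.; Orgogozo, F. (eds.): {\it Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque {\bf 363--364} (2014).
\bibitem[Kaw]{Kaw} Kawamata, Y.: {\it Characterization of abelian varieties}, Compositio Math. {\bf 43} (1981), 253--276.
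\bibitem[Kol]{Kol} Koll\'ar, J.: {\it Nonrational hypersurfaces}, J. Amer. Math. Soc. {\bf 8} (1995), 241--249.
\bibitem[KV]{KV} Kresch, A.; Vistoli, A.: {\it On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. {\bf 36} (2004), 188--192.
\bibitem[Lar]{Lar} Larson, R.: {\it Hopf algebra orders determined by group valuations}, J. Algebra {\bf 38} (1976), 414--452.
\bibitem[PS]{PS} Perry, A.; Schreieder, S.: {\it Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.
\bibitem[RG]{RG} Raynaud, M.; Gruson, L.: {\it Crit\`eres de platitude et de projectivit\'e}, Invent. Math. {\bf 13} (1971), 1--89.
\bibitem[TO]{TO} Tate, J.; Oort, F.: {\it Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 3} (1970), 1--21.
\bibitem[Tem1]{Tem1} Temkin, M.: {\it Stable modification of relative curves}, J. Algebraic Geom. {\bf 19} (2010), 603--677.
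\bibitem[Tem2]{Tem2} Temkin, M.: {\it Inseparable local uniformization}, J. Algebra {\bf 373} (2013), 65--119.
\bibitem[Tem3]{Tem3} Temkin, M.: {\it Tame distillation and desingularization by $p$-alterations}, Ann. of Math. {\bf 186} (2017), 97--126.
\end{thebibliography}
\end{document}
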